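\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\ve}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\up}{^{\uparrow}}

\title{Testing Monotonicity of Distributions over Every Partial Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How many samples does it take to tell whether a distribution on a partially
ordered set is monotone or far from monotone? On a chain with $N$ elements the
answer is about $\sqrt N$, on $N/2$ disjoint comparable pairs it is nearly $N$,
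and on an antichain it is zero. Nearly matching bounds have been known only for
a few special orders.

We characterize the sample complexity for every finite poset. It is
$\sqrt\nu+H$, up to subpolynomial factors and a polynomial change in the
distance parameter. Here $\nu$ is the size of the largest matching of comparable
pairs that fills a noticeable fraction of its upward closure, and $H$ is the
largest metric entropy of monotone Boolean functions on such a matching. We also
obtain the following.
\begin{itemize}
\item A single polynomial-time tester is optimal on every poset, up to
polylogarithmic factors in the number of samples and in the distance.
\item On the grid $[n]^d$, $\tilde O(n^{d/2})$ samples suffice in every
dimension $d$ once $n\ge\poly(1/\ve)$. The previous tester achieves this only
when $n$ is at least quadratic in $d$.
\item On a poset of width $w$, $\tilde O(\sqrt N+w)$ samples suffice, and this
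is tight.
\end{itemize}
The upper bound converts $\ell_1$ covers of monotone functions into a learner in
$\chi^2$-distance. The lower bound uses a form of moment matching that requires
no independence between domain elements.
\end{abstract}

\section{Introduction}

Many qualitative hypotheses about a distribution say that certain outcomes are
at least as likely as certain others. Such a hypothesis is described by a
partial order $P$ on the domain. A distribution $p$ satisfies it, and is called
\emph{monotone}, if $p(x)\le p(y)$ whenever $x\le y$. We study how the cost of
testing the hypothesis depends on the order.

\begin{center}
\framebox{\begin{minipage}{13.5cm}
For a poset $P$ with $N$ elements and $\ve>0$, determine $s(P,\ve)$, the least
number of samples with which one can accept every monotone distribution on $P$
and reject every distribution at total variation distance at least $\ve$ from
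all monotone ones, each with probability at least $2/3$.
\end{minipage}}
\end{center}

Batu, Kumar and Rubinfeld~\cite{BKR04} introduced the problem for chains and
grids. Bhattacharyya, Fischer, Rubinfeld and Valiant~\cite{BFRV11} posed it for
general posets. Acharya, Daskalakis and Kamath~\cite{ADK15} showed that
$\Theta(\sqrt N/\ve^2)$ is the answer for grids whose side is large compared
with the dimension and with $1/\ve$. Their method is to learn $p$ in
$\chi^2$-distance as if it were monotone, and then to check the result with a
$\chi^2$ statistic. Other posets behave differently. A perfect matching needs
$\Omega(N/\log N)$ samples, and the Boolean cube needs
$N^{1-O(\sqrt\ve)-o(1)}$~\cite{AGPRY19}. These results do not say which features
of a poset determine its sample complexity, or whether learning first can be
substantially beaten on some posets.

\paragraph{Our Contributions.}
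Call a set $M$ of disjoint comparable pairs \emph{$\delta$-heavy} if $|M|$ is at
least a $\delta$ fraction of the size of its upward closure. Let $\nu_\delta$ be
the size of the largest such set. Let $H_\delta$ be the largest metric entropy,
at scale $\delta$, of the monotone Boolean functions on such a set. Put
\[
\Phi_\delta(P)=\sqrt{\nu_\delta(P)}+H_\delta(P).
\]
\begin{enumerate}
\item We show that $\Phi$ characterizes the sample complexity. For an absolute
constant $C$, every poset $P$ and every integer $L\ge2$,
\[
s(P,\ve)\le\Big(\frac{\log N}{\ve}\Big)^{C}\big(1+\Phi_{\ve^C}(P)\big),
\qquad
s\big(P,(\delta/L)^C\big)\ge(\delta/L)^C\,\Phi_\delta(P)^{1-1/L}.
\]
See Theorem~\ref{thm:main}. The change of scale between $\ve$ and $\delta$ does
not depend on $N$. The theorem therefore gives, for every family of posets, the
exact exponent of the sample complexity in the limit of small constant distance
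(Corollary~\ref{cor:exp}).

\item We give a polynomial-time tester whose only inputs are $P$, $\ve$ and the
samples. On every poset, it is within a factor $\poly(\log N/\ve)$ of the best
tester for that poset at distance $\poly(\ve/\log N)$. See
Theorem~\ref{thm:eff}.

\item For the grid $[n]^d$ with $n\ge\poly(1/\ve)$, we show that
$n^{d/2}\poly(d\log n/\ve)$ samples suffice for all $d$. The bound
of~\cite{ADK15} contains the term $(d\log n/\ve^2)^d$, which exceeds the size of
the domain when $d\ge n$. We also give nearly tight bounds for posets of a given
width and for all posets of bounded height. See Corollary~\ref{cor:app}.
\end{enumerate}

Both of our testers learn part of the distribution and then run a $\chi^2$ test.
So the strategy of~\cite{ADK15}, applied to the right part of the domain, is
nearly optimal on every poset. The characterization compares complexities at
polynomially related distances. It does not determine $s(P,\ve)$ at one
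prescribed $\ve$, and we have not optimized $C$.

\paragraph{Related Work.}
The closest works are \cite{BFRV11,ADK15,AGPRY19}. The first proves a lower
bound of $N^{1-o(1)}$ for the matching poset, and lower bounds of order
$\sqrt N$ from large matchings of comparable pairs. The third obtains its lower
bounds by embedding matchings, and bounds $s(P,\ve)$ from above by counting the
vertex sets of matchings. Canonne, Diakonikolas, Gouleakis and
Rubinfeld~\cite{CDGR18} give a general tester for shape restrictions on a line.
Rubinfeld and Vasilyan~\cite{RV20} learn and test monotone distributions on the
Boolean cube with $o(N)$ samples. Our goal parallels that of Valiant and
Valiant~\cite{VV14}, who characterize identity testing for every reference
distribution. Metric entropy characterizes learning under a fixed
distribution~\cite{BI91}, so $H_\delta$ can be read as the cost of learning a
monotone Boolean function on a heavy matching.

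Moment matching is a standard source of lower
bounds~\cite{LNS99,RRSS09,Val11,WY19}. It was applied to monotonicity
in~\cite{AGPRY19} and by Cheng, Kane and Zheng~\cite{CKZ24}, and our weights are
of the Chebyshev type used in this literature. Those two applications perturb
disjoint pieces of the domain independently, whereas we start from an arbitrary
packing. For this we use the relation between maximal correlation and the
Hessian of entropy~\cite{AGKN13}, and we iterate a Poincar\'e inequality as in
Fathi's construction of higher-order Stein kernels~\cite{Fat18}. Our entropy
bound for grids combines Birg\'e's partition~\cite{Bir87} with the spectral
argument of Bshouty and Tamon~\cite{BT96}.

\section{Preliminaries}

Throughout, $P$ is a poset with $N\ge2$ elements, subsets carry the induced
order, and $\log$ is to base $2$. For $X\subseteq P$, we write $X\up$ for the
set of $y$ such that $y\ge x$ for some $x\in X$, and $X^>$ for the same set with
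strict inequality. An \emph{up-set} is a set with $X\up=X$, and a
\emph{down-set} is the complement of one. We write $f(X)=\sum_{x\in X}f(x)$. A
\emph{matching} $M$ is a set of disjoint pairs $(x,y)$ with $x<y$, and $V(M)$ is
its set of endpoints.

\begin{definition}
A nonempty matching $M$ is \emph{$\delta$-heavy} if $|M|\ge\delta\,|V(M)\up|$.
Its entropy $H_\delta(M)$ is the natural logarithm of the largest size of a
family of up-sets of $P$, any two of which differ on more than $\delta|M|$
elements of $V(M)$. We let $\nu_\delta(P)$ and $H_\delta(P)$ be the maxima of
$|M|$ and $H_\delta(M)$ over $\delta$-heavy matchings, or zero if there are
none.
\end{definition}

Both quantities can only grow as $\delta$ decreases. A \emph{$\beta$-net} of a
poset $B$ is a family of subsets of $B$ such that every up-set of $B$ is within
Hamming distance $\beta|B|$ of some member.

\begin{proposition}\label{prop:anti}
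If $V(M)$ contains an antichain $Z$ with $|Z|\ge4\delta|M|$, then
$H_\delta(M)\ge|Z|/8$.
\end{proposition}
\begin{proof}
Every $X\subseteq Z$ equals $X\up\cap Z$. A Hamming ball of radius $|Z|/4$
contains at most an $e^{-|Z|/8}$ fraction of the subsets of $Z$, so a greedy
packing is large enough.
\end{proof}

The next two facts follow from the triangle inequality.

\begin{proposition}\label{prop:dist}
The total variation distance from $p$ to the monotone distributions is at least
$\frac12\sum_{(x,y)\in M}(p(x)-p(y))_+$ for every matching $M$. It is at most
$\|p-f\|_1$ for every monotone function $f\ge0$.
\end{proposition}

We use the following tail bound of Gavinsky, Lovett, Saks and Srinivasan.

\begin{proposition}[\cite{GLSS15}]\label{prop:readk}
Consider $n$ events determined by independent random variables, where each
variable affects at most $\Delta$ of the events. The number of events that occur
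is at most its mean minus $\alpha n$ with probability at most
$e^{-2\alpha^2n/\Delta}$.
\end{proposition}

\paragraph{Poisson Sampling.}
A \emph{batch of size $m$} consists of $\mathrm{Poisson}(m)$ samples. We write
$\tilde p(x)$ for the number of occurrences of $x$ divided by $m$. The variables
$m\tilde p(x)$ are independent and Poisson with means $mp(x)$. By Bernstein's
inequality, for weights $0\le a(x)\le a_{\max}$, $\zeta\in(0,1]$ and $v>0$,
\begin{equation}\label{eq:bern}
\Pr\big[\,|\langle a,\tilde p-p\rangle|>\zeta(\langle a,p\rangle+v)\,\big]
\le2\exp\big(-\zeta^2mv/(4a_{\max})\big).
\end{equation}
If the batch sizes of an algorithm always total at most $m$, then it can be run
on $100m$ samples with an additional failure probability of $0.01$.

\section{Overview}

The upper bound has three steps, which we describe before the lower bound.

\paragraph{Choosing what to learn.}
Learning all of $p$ can be far harder than testing it, as an antichain shows. We
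maintain a monotone \emph{envelope} $r$ that bounds $p$ from above in mean
square. A linear program extracts from $r$ the part of the domain on which the
order constraints matter. We cut this part into \emph{windows} on which $r$ is
nearly constant. The windows are essentially covered by heavy matchings, so
their up-sets have small nets.

\paragraph{Learning in $\chi^2$-distance.}
A net approximates each level set of $p$ up to a small fraction of the window.
This is too coarse for a $\chi^2$ test, because a tiny level set on which $p$ is
large can dominate the $\chi^2$-distance. We use the fact that up-sets are
closed under unions. One net element describes a union of many tiny up-sets, so
each of them has a short description of its own with small \emph{relative}
error. This gives a mean-square learner on each window. Applying it for
$O(\log N)$ rounds shrinks the envelope until its relevant part has constant
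mass.

\paragraph{Testing.}
We check that the hypothesis is close to monotone, and that it agrees with $p$.
The second check costs about $\sqrt\nu+H$ samples.

\paragraph{The lower bound.}
From a packing of $e^H$ up-sets we extract a random up-set that satisfies a weak
Poincar\'e inequality. We perturb a uniform distribution by a weighted sum of
$L$ independent copies of its indicator. With far fewer than $H^{1-1/L}$
samples, the law of the data barely changes if we move the weights while fixing
their first $L-1$ power sums. We move them from nonnegative values, which give a
monotone distribution, to values that include a negative one.

\section{A Characterization for Every Poset}

Our main result is the following.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that for every poset $P$ with $N\ge2$
elements, all $\ve,\delta\in(0,1/2]$ and every integer $L\ge2$:
\begin{enumerate}[label=(\alph*)]
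\item $s(P,\ve)\le(\log N/\ve)^C\,\big(1+\Phi_{\ve^C}(P)\big)$;
\item $s\big(P,(\delta/L)^C\big)\ge(\delta/L)^C\,\Phi_\delta(P)^{1-1/L}$.
\end{enumerate}
\end{theorem}

Letting $L$ be an arbitrarily large constant gives an exact statement about
exponents.

\begin{corollary}\label{cor:exp}
For every sequence of posets $P_i$ with $|P_i|\to\infty$,
\[
\sup_{\ve>0}\ \limsup_{i}\frac{\log(1+s(P_i,\ve))}{\log|P_i|}
=\sup_{\delta>0}\ \limsup_{i}\frac{\log(1+\Phi_\delta(P_i))}{\log|P_i|}.
\]
\end{corollary}

The tester in Theorem~\ref{thm:main}(a) comes from the minimax theorem and is
not claimed to be efficient. A polylogarithmic change of scale gives an
efficient one.

\begin{theorem}\label{thm:eff}
There are absolute constants $C,C'$ and an algorithm that, given $P$ and
$\ve\in(0,1/2]$, tests monotonicity at distance $\ve$ in time $\poly(N,1/\ve)$.
With $\alpha=\ve/\log N$, the number of samples it uses is at most
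\[
\alpha^{-C}\big(1+\Phi_{\alpha^C}(P)\big)\ \le\
\alpha^{-C'}\big(1+s(P,\alpha^{C'})\big).
\]
\end{theorem}

The displayed inequality is Theorem~\ref{thm:main}(b) with
$L=\lceil\log N\rceil+1$, since $\Phi_\delta\le2N$. The following consequences
are proved in Appendix~\ref{app:app}.

\begin{corollary}\label{cor:app}
There is an absolute constant $C$ such that for all $\ve\in(0,1/2]$:
\begin{enumerate}[label=(\alph*)]
\item If $n\ge\ve^{-C}$, then $s([n]^d,\ve)\le n^{d/2}(d\log n/\ve)^C$ for every
$d\ge1$.
\item If every antichain of $P$ has at most $w$ elements, then
$(\sqrt N+w)(\log N/\ve)^C$ samples and polynomial time suffice. For $w$
disjoint chains of the same even length, $\Phi_\delta=\Omega(\sqrt N+w)$ for all
$\delta\le1/4$.
\item If every chain of $P$ has at most $a$ elements and $\delta\le1/(2a)$, then
$\nu_\delta/(4a)\le\Phi_\delta\le3\nu_\delta$.
\end{enumerate}
\end{corollary}

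\section{Learning in $\chi^2$-Distance}\label{sec:learn}

Fix parameters $0<\beta\le\eta\le1/100$, and set
\[
\delta=\beta\eta/6,\qquad H=1+H_\delta(P),\qquad \nu=\nu_\delta(P),\qquad
\ell=\log(2N/\eta).
\]
We begin with two structural lemmas, proved in Appendix~\ref{app:struct}.

\begin{lemma}\label{lem:decomp}
One can compute in polynomial time a partition $P=T\cup A\cup Q$ with the
following properties, where $P'=A\cup Q$.
\begin{enumerate}[label=(\roman*)]
\item $T$ is an up-set, $|T|\le16H$, and every element of $A$ is maximal in
$P'$.
\item Suppose $B\subseteq Q$ lies in an up-set $Y$ of $P'$ with
$|B|\ge\eta|Y|$. Then $|B|\le3\nu+16H$, and $B$ has a $\beta$-net of size at
most $e^{16H}$.
\end{enumerate}
\end{lemma}

The set $T$ is small enough to be handled directly, so we learn only on $P'$.
For a monotone function $r:P'\to[0,1]$, define
\[
\Lambda(f)=f(Q)-\eta f(A),\qquad
\Psi(r)=\max\{\Lambda(f):\ f\text{ monotone on }P',\ 0\le f\le r\}.
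\]

\begin{lemma}\label{lem:core}
Given a monotone $r:P'\to[0,1]$, one can compute in polynomial time a maximizer
$g$ for $\Psi(r)$, an up-set $S_0$ of $P'$, and at most $\ell$ disjoint
\emph{windows} $B_t\subseteq Q\setminus S_0$, indexed by powers of two
$t\in[\eta/N,1]$. With $S_1=\bigcup_tB_t$ and $S=S_0\cup S_1$, they satisfy:
\begin{enumerate}[label=(\roman*)]
\item $|S_0|\le16H/\eta^2$.
\item On $B_t$ we have $t<g\le r\le4t$. Moreover $t|B_t|\ge\eta/\ell$,
$|B_t|\le3\nu+16H$, and $B_t$ has a $\beta$-net of size at most $e^{16H}$.
\item $g(S_1)\le2\Psi(r)$ and $g(P'\setminus S)\le12\eta\Psi(r)+4\eta$.
\item Every monotone $f$ with $0\le f\le r$ has
$f(Q\setminus S)\le g(P'\setminus S)+\eta f(A)$, and hence
$\Lambda(f)\le f(S)+g(P'\setminus S)$.
\end{enumerate}
\end{lemma}

The main step is to learn on one window. The next lemma assumes only a second
moment bound, so $p$ may exceed $t$ by an arbitrary factor on small sets.

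\begin{lemma}\label{lem:window}
There are absolute constants $c_1,C_1>0$ for which the following holds. Let
$B\subseteq P$ have a $c_1\eta^4$-net of size at most $e^h$, where $h\ge1$. Let
$p$ be drawn from a known, finitely supported prior on monotone distributions,
with $t^2\le\E\,p(x)^2\le16t^2$ for all $x\in B$. From a batch of size
\[
m\ge\frac{C_1h\log(N/(\eta t))}{\eta^6\,t|B|}
\]
one can compute $\hat p:B\to[0,1]$ with
$\E\sum_{x\in B}(\hat p(x)-p(x))^2\le\eta^2t^2|B|$.
\end{lemma}

Our learners output the objects $g,S_0,S_1$ of Lemma~\ref{lem:core} for some
$r$, together with a function $\hat p:S_1\to[0,1]$. We aim for the following
bounds, with absolute implied constants:
\begin{equation}\label{eq:goal}
\begin{gathered}
g(S_1)=O(1),\qquad \sum_{S_1}\frac{p^2}{g}=O(1),\qquad
\chi:=\sum_{S_1}\frac{(p-\hat p)^2}{g}=O(\eta^2),\\
g(P'\setminus S)=O(\eta),\qquad p(Q\setminus S)=O(\eta).
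\end{gathered}
\end{equation}

\begin{lemma}\label{lem:bayes}
Let $\beta=c_1\eta^4$. For every finitely supported prior on monotone
distributions, there is a learner whose batch sizes always total at most
$H\poly(\ell/\eta)$ and for which \eqref{eq:goal} holds in expectation over the
prior and the samples.
\end{lemma}

\begin{lemma}\label{lem:flow}
Let $\beta=\eta^2/(768\ell)$. There is a polynomial-time learner, given only $P$
and $\eta$, whose batch sizes always total at most $H\poly(\ell/\eta)$. For
every monotone $p$, it achieves \eqref{eq:goal} with probability at least
$0.99$.
\end{lemma}

Lemmas~\ref{lem:window} and~\ref{lem:bayes} are proved in
Appendix~\ref{app:learn}, and Lemma~\ref{lem:flow} in Appendix~\ref{app:flow}.

\section{Testing Monotonicity}

We now prove Theorem~\ref{thm:main}(a) and Theorem~\ref{thm:eff}. Let
$\theta=\ve/25$ and let $K$ be a large absolute constant. Let $\eta=c_2\theta^2$,
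where $c_2$ is small in terms of $K$, and put $\chi_0=\theta^2/K$. Terms and
checks that refer to an empty set are omitted below.

\begin{center}
\framebox{\begin{minipage}{15cm}
\textbf{Algorithm 1.} Run a learner from Section~\ref{sec:learn}, and let
$g_{\min}=\min_{S_1}g$. Draw a fresh batch $\tilde p$ of size
\[
m=C_2\,\theta^{-2}\big(1+|S_0|+|T|\log N+g_{\min}^{-1/2}\big),
\]
where $C_2$ is large in terms of $K$. Let $q$ equal $\tilde p$ on $S_0$,
$\hat p$ on $S_1$, and $0$ on $P'\setminus S$. Accept if and only if all of the
following hold.
\begin{enumerate}
\item $g(S_1)\le K$ and $\sum_{S_1}q^2/g\le K$.
\item $q$ is within $\ell_1$ distance $2\theta$ of a nonnegative monotone
function on $P'$.
\item $\tilde p(Q\setminus S)\le2\theta$.
\item $\tilde p(x)+1/|T|\le(1+3\theta)(\tilde p(y)+1/|T|)$ whenever $x<y$ and
$y\in T$.
\item $Z:=\sum_{S_1}\big((\tilde p-q)^2-\tilde p/m\big)/g\le\chi_0$.
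\end{enumerate}
\end{minipage}}
\end{center}

By Lemma~\ref{lem:core}(ii), $1/g_{\min}\le\ell(3\nu+16H)/\eta$. So on every
input the batch sizes total at most $(\sqrt\nu+H)\poly(\ell/\eta)$. Check 2 is a
linear program.

\paragraph{Accuracy of the estimates.}
Fix any distribution $p$ and any output of the learner. We claim that with
probability at least $0.99$,
\begin{equation}\label{eq:acc}
\begin{gathered}
\sum_{S_0}|\tilde p-p|\le\theta,\qquad
|\tilde p(Q\setminus S)-p(Q\setminus S)|\le\theta,\\
|\tilde p(x)-p(x)|\le\theta\big(p(x)+1/|T|\big)\ \text{ for all }x,\qquad
|Z-\chi|\le\frac{\chi_0+\chi}{10}\ \text{ if check 1 passes.}
\end{gathered}
\end{equation}
The first bound follows from $\E\sum_{S_0}|\tilde p-p|\le\sqrt{|S_0|/m}$. The
next two follow from \eqref{eq:bern}. The statistic $Z$ is a reweighting of the
one in~\cite{ADK15}. The Poisson moment formulas give $\E Z=\chi$ and
\[
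\Var Z=\sum_{S_1}\Big(\frac{2p^2}{m^2g^2}+\frac{4p(p-q)^2}{mg^2}\Big)
\le\frac{2b^2}{m^2}+\frac{4b\chi}{m},\qquad\text{where }
b^2=\sum_{S_1}\frac{p^2}{g^2}.
\]
If check 1 passes, then
$b^2\le2(K+\chi)/g_{\min}\le2K(\chi_0+\chi)^2/(\chi_0^2\,g_{\min})$. Hence
$b/m\le10^{-6}(\chi_0+\chi)$, and Chebyshev's inequality gives the last bound.
Assume \eqref{eq:acc} from now on.

\paragraph{Soundness.}
Suppose the algorithm accepts. Then $\chi\le2\chi_0$, so
$\sum_{S_1}|p-q|\le\sqrt{\chi\,g(S_1)}\le2\theta$. Also
$p(Q\setminus S)\le3\theta$. Take the monotone function from check 2 and add
$p\one_{A\setminus S}$ to it. The result $f$ is monotone on $P'$, because the
elements of $A$ are maximal, and $\sum_{P'}|f-p|\le8\theta$.

By check 4, $p(x)+1/|T|\le(1+6\theta)(p(y)+1/|T|)$ whenever $x<y\in T$. Define
\[
F(y)=\max_{x\le y}p(x)\quad(y\in T),\qquad
F(x)=\min\Big(f(x),\ \min_{y\in T,\,y>x}F(y)\Big)\quad(x\in P').
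\]
Since $T$ is an up-set, $F$ is monotone on $P$. We have
$\sum_T|F-p|\le12\theta$. On $P'$ the inner minimum is at least $p(x)$, so
$|F-p|\le|f-p|$ there. Thus $\|F-p\|_1\le20\theta<\ve$, and $p$ is not $\ve$-far
from monotone by Proposition~\ref{prop:dist}.

\paragraph{Completeness.}
Let $p$ be monotone. Check 4 passes by \eqref{eq:acc}. The function
\[
f=\max\big(\min(p,\,g/\sqrt\eta),\ p\one_{S_0}\big)
\]
is monotone on $P'$, and
\[
\sum_{P'}|f-p\one_S|\le\frac{g(P'\setminus S)}{\sqrt\eta}
+\sqrt\eta\sum_{S_1}\frac{p^2}{g}.
\]
Suppose \eqref{eq:goal} holds. Then this quantity is $O(\sqrt\eta)$, and
$\sum_{P'}|q-p\one_S|\le\theta+O(\eta)$, so check 2 passes. Check 1 passes
because $\sum q^2/g\le2\sum p^2/g+2\chi$. Checks 3 and 5 pass because
$p(Q\setminus S)\le\theta$ and $\chi\le\chi_0/2$.

With the learner of Lemma~\ref{lem:flow} we have $\delta=\Theta(\eta^3/\ell)$.
This proves Theorem~\ref{thm:eff}.

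With the learner of Lemma~\ref{lem:bayes} we have $\delta=\Theta(\ve^{10})$. By
Markov's inequality, \eqref{eq:goal} holds with larger constants with
probability at least $0.9$. The resulting test depends on the prior, but its
sample bound $m'$ and its soundness do not. The tests $P^{m'}\to[0,1]$ that
accept every $\ve$-far distribution with probability at most $1/3$ form a
compact convex set. For every finitely supported prior, we have found a member
of this set whose average acceptance probability is at least $2/3$. By the
minimax theorem, for every finite set of monotone distributions some member
accepts each of them with probability at least $2/3$. By compactness, one member
does so for all monotone distributions. This proves
Theorem~\ref{thm:main}(a).\qed

\section{Lower Bounds}

An \emph{exponential polynomial} on $\mathbb R^n$ is a finite sum of terms
$R(x)e^{\langle a,x\rangle}$ with $R$ a polynomial. We write $\nabla^lF$ for the
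tensor of $l$th partial derivatives, and $\|\nabla^lF\|^2$ for the sum of the
squares of its $n^l$ entries.

\begin{definition}
A random vector $X\in\{0,1\}^n$ is \emph{$\kappa$-smooth} if every exponential
polynomial $F$ satisfies
\[
\Var F(X)\le\sum_{l\ge1}\frac{\kappa^l}{l!}\,\E\|\nabla^lF(X)\|^2 .
\]
\end{definition}

Every large family of sets carries a smooth distribution, and smoothness
suffices for moment matching. The two lemmas below make no reference to posets.
They are proved in Appendix~\ref{app:lb}.

\begin{lemma}\label{lem:smooth}
\begin{enumerate}[label=(\roman*)]
\item If $\mathcal F\subseteq\{0,1\}^n$ and $k=\ln|\mathcal F|\ge3$, then there
is an $\frac{n}{2k}$-smooth random vector in $\mathcal F$, two independent
copies of which differ with probability at least $1/4$.
\item If $X$ is $\kappa$-smooth, then so are $\one-X$ and the coordinatewise
product of $X$ with a fixed vector in $\{0,1\}^n$. The coordinatewise product of
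$j$ independent copies of $X$ is $j\kappa$-smooth.
\end{enumerate}
\end{lemma}

For $i=0,\dots,L-1$, define
\[
w_i(\phi)=\frac{\cos(\pi/L)-\cos(\phi+2\pi i/L)}{4L}.
\]
All these weights are nonnegative at $\phi=\pi/L$, whereas
$w_0(0)\le-1/(2L^3)$.

\begin{lemma}\label{lem:mm}
Let $X_0,\dots,X_{L-1}$ be independent copies of an $(n/K)$-smooth vector in
$\{0,1\}^n$, for some $K>0$. Let $\sigma\in\{-1,1\}$ and
\[
\lambda_\phi=\one+\sigma\sum_iw_i(\phi)X_i\in[1/2,3/2]^n .
\]
Let $\mathbb P_\phi$ be the law of a vector whose coordinates, given
$\lambda_\phi$, are independent and Poisson with mean vector $m\lambda_\phi/n$.
If $m\le K$, then
\[
\dtv(\mathbb P_0,\mathbb P_{\pi/L})\le2\sqrt{m^L/K^{L-1}}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Let $M$ be any $\delta$-heavy matching, $Y=V(M)\up$ and $n=|Y|$. A nonnegative
monotone function on $Y$, extended by zero, is monotone on $P$. It suffices to
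prove the bound separately for $\sqrt{|M|}$ and for $H_\delta(M)^{1-1/L}$.

\emph{The square root term.} We use the paired perturbation of
Paninski~\cite{Pan08}. Start from the uniform distribution on $Y$. Independently
for each pair of $M$, move the mass of a uniformly chosen endpoint to the other
endpoint. With probability at least $1/2$, at least half of the pairs are
violated, and then the result is $\delta/2$-far from monotone. A sequence of $m$
samples can be coupled with uniform samples from $Y$ unless some pair is hit
twice, which has probability at most $m^2/n$. Hence
$s(P,\delta/2)=\Omega(\sqrt n)$. In particular $s(P,\delta/2)\ge1$, so we may
assume that $k=H_\delta(M)\ge3$.

\emph{Many uncertain elements.} Intersect the up-sets in the definition of
$H_\delta(M)$ with $Y$, and apply Lemma~\ref{lem:smooth}(i). This gives a random
up-set $U\subseteq Y$ whose indicator is $\frac n{2k}$-smooth. With
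$a_v=\Pr[v\in U]$, comparing two independent copies gives
$\sum_{v\in V(M)}2a_v(1-a_v)\ge\delta|M|/4$. Let $\gamma=\delta/32$ and
$B=\{v\in V(M):\gamma\le a_v\le1-\gamma\}$. The elements outside $B$ contribute
at most $\delta|M|/8$ to the sum, so $|B|\ge\delta|M|/4\ge\delta^2n/4$.

\emph{A matching across a cut.} We claim that there are a matching $J$ in $Y$
with $|J|\ge|B|/4$ and a set $R$, which is an up-set or a down-set of $Y$, such
that each pair of $J$ has exactly one endpoint in $R$, and this endpoint lies in
$B$.

Repeatedly remove from $B$ a pair $x<y$ with $x$ minimal and $y$ maximal among
the remaining elements, until an antichain remains. No removed $x$ lies above a
removed $y$, since this would contradict the choice of whichever was removed
first. So if at least $|B|/4$ pairs are removed, we take them as $J$ and let $R$
be the upward closure of their upper endpoints.

Otherwise the antichain has more than $|B|/2$ elements. It has a subset $Z$ of
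size at least $|B|/4$ that consists only of upper endpoints of $M$, or only of
lower endpoints. Let $J$ consist of the corresponding pairs of $M$. Let $R$ be
the upward closure of $Z$ in the first case, and its downward closure in $Y$ in
the second. Since $Z$ is an antichain, $R$ avoids the other endpoints. This
proves the claim.

\emph{The hard instances.} If $R$ is an up-set, let $\sigma=1$ and $W=R\cap U$.
Otherwise let $\sigma=-1$ and $W=R\setminus U$. Let $X$ be the indicator of the
intersection of $j$ independent copies of $W$. Then $\sigma X$ is monotone on
$Y$. For $(x,y)\in J$, the variable $\sigma(X(y)-X(x))$ is Bernoulli with mean
$a^j$, for some $a\in[\gamma,1-\gamma]$ that depends on the pair.

Put $\rho=\gamma/L$. The least $j\ge1$ with $a^j\le1/L$ satisfies $a^j\ge\rho$
and $j\le1/\rho$. Fix the most common such $j$ and discard the other pairs, so
that $|J|\ge\rho\delta^2n/16$. By Lemma~\ref{lem:smooth}(ii), $X$ is
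$(n/K)$-smooth with $K=2\rho k$.

Form $\lambda_\phi$ as in Lemma~\ref{lem:mm}. The function $\lambda_{\pi/L}$ is
always monotone. For a given pair of $J$, with probability at least
$\rho(1-1/L)^{L-1}\ge\rho/3$, only $X_0$ differs at its two endpoints. In that
case $\lambda_0$ violates the pair by at least $1/(2L^3)$. So with probability
at least $\rho/6$, this happens for at least a $\rho/6$ fraction of $J$. By
Proposition~\ref{prop:dist}, $\lambda_0/\|\lambda_0\|_1$ is then $\ve_0$-far
from monotone, where $\ve_0=\rho^2\delta^2/(576L^3)$.

Given $\lambda_\phi$, the counts in Lemma~\ref{lem:mm} form a batch of size at
least $m/2$ from $\lambda_\phi/\|\lambda_\phi\|_1$. For some
$1\le m=O(s(P,\ve_0)\log(1/\rho))$, a majority vote over runs of an optimal
tester has error at most $\rho/100$ on such a batch. Hence
$\dtv(\mathbb P_0,\mathbb P_{\pi/L})\ge\rho/10$. By Lemma~\ref{lem:mm}, either
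$m>K$ or $m^L\ge(\rho/20)^2K^{L-1}$. In both cases
\[
m\ge(\rho/20)K^{1-1/L}\ge(\rho^2/10)\,k^{1-1/L}.
\]
Both $\rho$ and $\ve_0$ are at least $(\delta/L)^{O(1)}$, which completes the
proof.
\end{proof}

\appendix

\section{Details on the Structural Results}\label{app:struct}

\subsection{Proof of Lemma~\ref{lem:decomp}}
Let $X_0$ maximize $|X|-2|X^>|$ over $X\subseteq P$. Finding it is a minimum cut
problem. Put $T=X_0^>$, which is an up-set. Adding an element of $T$ to $X_0$
does not enlarge $X_0^>$, so $T\subseteq X_0$. Let $A=X_0\setminus T$ and
$Q=P\setminus X_0$. Since $A^>\subseteq T$, the elements of $A$ are maximal in
$P'$. In particular $A$ is an antichain.

Let $T'\subseteq T$. Deleting from $X_0$ all elements that lie strictly below
some element of $T'$ removes $T'$ from $X_0^>$. By optimality, there are at
least $2|T'|$ such elements. By Hall's theorem, we can assign to each $y\in T$
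two elements of $X_0$ strictly below it, with no element used twice. At least
$|T|$ of the assigned elements lie in $A$. So if $T$ is nonempty, there is a
matching $M$ from $A$ to $T$ with $|M|\ge|T|/2$. It has
$|V(M)\up|\le|M|+|T|\le3|M|$, so it is $\delta$-heavy.
Proposition~\ref{prop:anti} gives $|T|\le16H$, which proves (i).

For $X\subseteq Q$, comparing $X_0$ with $X_0\cup X$ gives $|X|\le2|X^>|$. By
Hall's theorem there is a map $\psi:Q\to P$ with $\psi(x)>x$ that takes each
value at most twice.

Let $B$ and $Y$ be as in (ii). If $|B|\le|T|$, take all subsets of $B$ as the
net. Otherwise $|B\up|\le|Y|+|T|\le2|B|/\eta$. The edges $(x,\psi(x))$ with
$x\in B$ form a forest of maximum degree at most $3$. So they split into three
matchings $M_1,M_2,M_3$, whose sets of lower endpoints $B_1,B_2,B_3$ partition
$B$. If $|M_i|\ge\beta|B|/3$, then $M_i$ is $\delta$-heavy. This applies to the
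largest one, so $|B|\le3\nu$.

For such an $M_i$, a maximum packing has at most $e^H$ members, and it
approximates every up-set on $B_i$ within $\delta|M_i|\le\beta|B|/3$. For the
other $M_i$, the empty set approximates every subset of $B_i$ within
$\beta|B|/3$. Every up-set of $B$ is the intersection of $B$ with an up-set of
$P$. Combining the three approximations therefore gives a $\beta$-net of size at
most $e^{3H}$.\qed

\subsection{Proof of Lemma~\ref{lem:core}}
Compute a maximizer $g$ by linear programming, and let $Y_t=\{g>t\}$ for
$t\ge0$. We use two consequences of optimality. First, if $f$ is monotone and
$0\le f\le r$, then $\Lambda(\max(f,g))\le\Lambda(g)$. That is,
\begin{equation}\label{eq:opt}
\sum_Q(f-g)_+\le\eta\sum_A(f-g)_+ .
\end{equation}
This implies (iv) for any set $S$. Second, every up-set $Y'\subseteq Y_t$ of
$P'$ satisfies
\begin{equation}\label{eq:level}
\Lambda(\one_{Y'})\le\Lambda(\one_{Y_t}),
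\end{equation}
because $g-\zeta\one_{Y_t}+\zeta\one_{Y'}$ is feasible for small $\zeta>0$.

\paragraph{The set $S_0$.}
Let $\tau$ be the least $t\ge0$ with $|Y_t\cap A|\ge\eta|Y_t\cap Q|$. It exists
because the empty set satisfies this condition. Put $S_0=Y_\tau$, so that
$|S_0\cap A|\ge\eta|S_0|/2$. To prove (i) we may assume $|S_0|>|T|$.

Let $M$ be a maximum matching from $S_0\cap Q$ to $S_0\cap A$. By K\"onig's
theorem, the comparable pairs between these sets have a vertex cover
$Q_c\cup A_c$ of size $|M|$. The up-set $Y'$ of $P'$ generated by
$(S_0\cap Q)\setminus Q_c$ meets $A$ only in $A_c$. So \eqref{eq:level} gives
\[
|S_0\cap Q|-|Q_c|-\eta|A_c|\le|S_0\cap Q|-\eta|S_0\cap A|.
\]
Hence $|M|\ge\eta|S_0\cap A|\ge\eta^2|S_0|/2$. Since
$|V(M)\up|\le|S_0|+|T|\le2|S_0|$, the matching $M$ is $\delta$-heavy. Its upper
endpoints form an antichain, so $|M|\le8H$ by Proposition~\ref{prop:anti}. This
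proves (i).

\paragraph{The windows.}
Let $\bar g=\min(g,\tau)$, which equals $g$ outside $S_0$. Integrating
$|Y_t\cap A|\le\eta|Y_t\cap Q|$ over $t<\tau$ gives $\bar g(A)\le\eta\bar g(Q)$.
Therefore
\[
\|\bar g\|_1\le2\Lambda(\bar g)\le2\Psi(r).
\]
For each power of two $t\le1$, let
\[
B_t=\{x\in Q\setminus S_0:\ t<g(x)\le2t,\ r(x)\le2g(x)\}.
\]
Keep $B_t$ as a window if $|B_t|\ge\eta|Y_t|$, $t\ge\eta/N$ and
$t|B_t|\ge\eta/\ell$. Then (ii) follows from Lemma~\ref{lem:decomp}, and
$g(S_1)\le\|\bar g\|_1\le2\Psi(r)$. The $g$-mass outside $S$ comes from four
sources.
\begin{itemize}
\item The set $A\setminus S_0$ has mass at most $\bar g(A)\le\eta\|\bar g\|_1$.
\item The elements of $Q\setminus S_0$ with $r>2g$ have mass at most
$\eta\bar g(A)$, by \eqref{eq:opt} with $f=\min(g+\bar g,r)$.
\item A nonempty $B_t$ has $t<\tau$. So the sets with $|B_t|<\eta|Y_t|$ have
total mass at most $2\eta\sum_{t<\tau}t|Y_t|\le4\eta\|\bar g\|_1$, where the sum
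is over powers of two.
\item The sets with $t<\eta/N$ have total mass at most $2\eta$. So do the at
most $\ell$ other sets with $t|B_t|<\eta/\ell$.
\end{itemize}
The total is at most $6\eta\|\bar g\|_1+4\eta$, which proves (iii).\qed

\section{Details on Learning}\label{app:learn}

\subsection{Proof of Lemma~\ref{lem:window}}
All sets and functions in this proof live on $B$. Let $\zeta=\eta^2/169$ and
$c=e^{-16}$. Choose $c_1$ so that the given net $\mathcal N$ is a $\beta$-net
with $\beta=c^2\zeta^2/16$. For each nonempty up-set $V$, let
\[
\mu(V)=t^{-2}\,\E\int_0^1\one\big[\{p>s\}=V\big]\,2s\,ds .
\]
We consider only sets with $\mu(V)>0$. For every $x$,
\[
a(x):=\sum_{V\ni x}\mu(V)=t^{-2}\,\E\,p(x)^2\in[1,16].
\]

\paragraph{Part 1: a random union.}
Let $\xi_V$ be independent Poisson variables with means $\mu(V)$. Let $W$ be the
union of the sets $V$ with $\xi_V>0$. It is an up-set, and
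$\Pr[x\notin W]=e^{-a(x)}\ge c$. Fix a map $z$ that sends each up-set to a
nearest member of $\mathcal N$. Let $\Pi_0$ be the law of $z(W)$, let $\Pi_V$ be
the law of $z(W\cup V)$, and let $D_V=D(\Pi_V\|\Pi_0)$ be their relative
entropy. For every function $f$, the Poisson distribution satisfies
\begin{equation}\label{eq:mecke}
\E[\xi_Vf(W)]=\mu(V)\,\E f(W\cup V).
\end{equation}
In particular the density $\rho_V=d\Pi_V/d\Pi_0$ exists.

For each $E$ in the support of $\Pi_0$, the variable
\[
R_E=\prod_V\rho_V(E)^{\xi_V}e^{-\mu(V)(\rho_V(E)-1)}
\]
has mean $1$. By Jensen's inequality,
$\E\ln R_{z(W)}\le\ln\E\sum_ER_E\le h$. We evaluate the left side using
\eqref{eq:mecke} and $\E\rho_V(z(W))=1$, and obtain
\begin{equation}\label{eq:info}
\sum_V\mu(V)D_V\le h .
\end{equation}

Next let $f_x(W)=\one[x\in z(W)]-\one[x\in W]$, and define
\begin{align*}
e_V(x)&=\E f_x(W\cup V)-\E f_x(W)\\
&=\Pr[x\in z(W\cup V)]-\Pr[x\in z(W)]-e^{-a(x)}\one_V(x).
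\end{align*}
The variables $(\xi_V-\mu(V))/\sqrt{\mu(V)}$ are orthonormal. By
\eqref{eq:mecke}, their inner products with $f_x(W)$ are
$\sqrt{\mu(V)}\,e_V(x)$. Bessel's inequality, summed over $x$, gives
\begin{equation}\label{eq:bessel}
\sum_V\mu(V)\|e_V\|_2^2\le\E|z(W)\triangle W|\le\beta|B| .
\end{equation}

Let $\omega=h/(\zeta|B|)$. Call $V$ \emph{good} if $D_V\le\omega|V|$ and at most
$\zeta|V|$ elements of $B$ have $|e_V(x)|>c/4$. By \eqref{eq:info} and
\eqref{eq:bessel},
\begin{equation}\label{eq:bad}
\sum_{V\text{ not good}}\mu(V)|V|\le\frac h\omega+\frac{16\beta|B|}{c^2\zeta}
=2\zeta|B| .
\end{equation}
A good $V$ contains some $x$ with $|e_V(x)|\le c/4$. For this $x$, the
probabilities of containing $x$ under $\Pi_V$ and $\Pi_0$ differ by at least
$3c/4$. Pinsker's inequality then gives
\begin{equation}\label{eq:minsize}
\omega|V|\ge D_V\ge c^2\qquad\text{for every good }V .
\end{equation}

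\paragraph{Part 2: short descriptions of good sets.}
Consider the following decoder. Given $j$ members of $\mathcal N$, it outputs
the set of $x$ whose frequency among them exceeds $\Pr[x\in z(W)]+c/2$. Take
$j=O(\log N)$ large enough, and let $V$ be good. If the inputs are independent
draws from $\Pi_V$, then by Hoeffding's inequality, with probability at least
$1/2$, every frequency differs from its mean by less than $c/4$. The output is
then within Hamming distance $\zeta|V|$ of $V$.

Suppose instead that the inputs are drawn from $\Pi_0$, and let $\alpha$ be the
probability that the output is within $\zeta|V|$ of $V$. The data processing
inequality gives $jD_V\ge\frac12\ln(1/\alpha)-\ln2$. So
$\alpha\ge\frac14e^{-2j\omega|V|}$.

For each $v$ that is the size of a good set, run the decoder
$\lceil4Ne^{2j\omega v}\rceil$ times on independent inputs from $\Pi_0$. A given
good set of size $v$ is approximated by none of the outputs with probability at
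most $e^{-N}$. There are at most $2^N$ sets, so we can fix outputs that
approximate all good sets of size $v$. Discard those with fewer than $v/2$
elements, and let $\mathcal L$ be the union of the resulting lists over $v$.
Every good $V$ now has a set $E_V\in\mathcal L$ with
$|E_V\triangle V|\le\zeta|V|$. By \eqref{eq:minsize}, the list for $v$ has size
$e^{O(\omega v\log N)}$, and for some $\Gamma=O(\omega\log(N/(\zeta t)))$,
\begin{equation}\label{eq:kraft}
\sum_{E\in\mathcal L}e^{-\Gamma|E|}\le\zeta t^2/2 .
\end{equation}

\paragraph{Part 3: approximation.}
Let $\mathcal K$ be the convex cone generated by the vectors $\one_E$ with
$E\in\mathcal L$. Put $E_V=\emptyset$ if $V$ is empty or not good. Write
$V_s=\{p>s\}$, and let $f=\int_0^1\one_{E_{V_s}}ds\in\mathcal K$. Every
measurable $I\subseteq[0,1]$ satisfies $|I|^2\le\int_I2s\,ds$. Apply this, for
each $x$, to the set of $s$ with $x\in V_s\triangle E_{V_s}$. Together with
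\eqref{eq:bad} and $\sum_V\mu(V)|V|\le16|B|$, this gives
\begin{equation}\label{eq:approx}
\E\|p-f\|_2^2\le t^2\sum_V\mu(V)\,|V\triangle E_V|\le18\,\zeta t^2|B| .
\end{equation}

\paragraph{Part 4: estimation.}
For large $C_1$ we have $m\ge4\Gamma/(\zeta^2t)$. Condition on $p$. By
\eqref{eq:bern} and \eqref{eq:kraft}, except with probability $\zeta t^2$, every
$E\in\mathcal L$ satisfies $|\tilde p(E)-p(E)|\le\zeta(p(E)+t|E|)$. Put
$b=\|p+t\one\|_2$. On this event, every $u\in\mathcal K$ satisfies
\[
|\langle u,\tilde p-p\rangle|\le\zeta\langle u,p+t\one\rangle
\le\zeta b\|u\|_2 .
\]
Let $\hat f$ and $f^*$ be the Euclidean projections of $\tilde p$ and $p$ onto
$\mathcal K$. Then $\|f^*\|_2\le b$. Also
$\|\hat f\|_2^2=\langle\hat f,\tilde p\rangle\le2b\|\hat f\|_2$, so
$\|\hat f\|_2\le2b$. Since $\|\hat f-\tilde p\|_2\le\|f^*-\tilde p\|_2$,
\[
\|\hat f-p\|_2^2\le\|f^*-p\|_2^2+2\langle\hat f-f^*,\tilde p-p\rangle
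\le\|f-p\|_2^2+6\zeta b^2 .
\]
Output $\hat p=\min(\hat f,1)$. The truncation does not increase the squared
error, and it bounds that error by $|B|$ on the exceptional event. Since
$\E b^2\le25t^2|B|$, \eqref{eq:approx} gives
$\E\|\hat p-p\|_2^2\le(18+150+1)\zeta t^2|B|=\eta^2t^2|B|$.\qed

\subsection{Proof of Lemma~\ref{lem:bayes}}
The learner works in rounds. If the samples ever have probability zero under the
prior, the tester stops and rejects. At the start of a round, let
\[
r(x)=\E[\,p(x)^2\mid\text{past samples}\,]^{1/2},
\]
which is monotone on $P'$, and apply Lemma~\ref{lem:core} to $r$. Draw a batch
of size $m=H\poly(\ell/\eta)$. By parts (i) and (ii) of that lemma, we can
choose $m$ so that $m\ge|S_0|$ and so that Lemma~\ref{lem:window} applies to
every window, with the current posterior as its prior.

Let $q'(x)$ and $\sigma'(x)$ be the posterior mean and standard deviation of
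$p(x)$ after this batch. The new envelope satisfies $r'\le q'+\sigma'$. In this
paragraph, expectations are conditional on the earlier rounds. The posterior
mean minimizes mean squared error. Comparing it with $\tilde p$ on $S_0$ and with
the estimator of Lemma~\ref{lem:window} on each window, and using
Cauchy--Schwarz, we get
\[
\E\sigma'(S_0)\le\sqrt{|S_0|/m}\le1,\qquad
\E\sigma'(B_t)\le\eta t|B_t|\le\eta\,g(B_t).
\]
So $\E r'(S)\le2+2\eta\Psi(r)$. Let $g'$ be the maximizer for $\Psi(r')$, and
let $f=\E g'$. Then $f$ is monotone, and $f\le\E r'\le r$ by Jensen's
inequality. By parts (iii) and (iv) of Lemma~\ref{lem:core},
\[
\E\Psi(r')=\Lambda(f)\le\E r'(S)+g(P'\setminus S)
\le3+14\eta\Psi(r)\le3+\tfrac12\Psi(r).
\]

Initially $\Psi\le N$, so after $\lceil\log N\rceil$ rounds the unconditional
expectation satisfies $\E\Psi(r)\le7$. Output the objects $g,S_0,S_1$ for this
$r$, and use one more batch to obtain $\hat p$ from Lemma~\ref{lem:window} on
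each window. Lemma~\ref{lem:core}(iii) gives $\E g(S_1)\le14$ and
$\E g(P'\setminus S)=O(\eta)$. Since $r\le4g$ on $S_1$, we have
$\E\sum_{S_1}p^2/g\le16\,\E g(S_1)$. Since $g>t$ on $B_t$, we have
$\E\chi\le\eta^2\,\E g(S_1)$. Finally, the posterior mean of $p$ before the last
batch is monotone and at most $r$. Applying Lemma~\ref{lem:core}(iv) to it gives
$\E p(Q\setminus S)\le\E g(P'\setminus S)+\eta=O(\eta)$.\qed

\section{Details on Efficient Learning}\label{app:flow}

We prove Lemma~\ref{lem:flow}. Let $\zeta=\eta^2/24$, so that
$\beta=\zeta/(32\ell)$. The learner bounds $p(x)$ from above by averaging over
elements above $x$. A \emph{$D$-kernel} on $B$ is a matrix with entries
$0\le k(x,y)\le D/|B|$ that is supported on pairs $x\le y$, has all row and
column sums at most $1$, and has total sum at least $(1-\zeta)|B|$. A maximum
flow computation finds one if it exists.

\begin{lemma}\label{lem:kernel}
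If $B$ has a $\beta$-net of size at most $e^h$ but has no $D$-kernel, then
$D\le512\,h\ell/\zeta$.
\end{lemma}
\begin{proof}
Let $e(R,R')$ be the number of pairs $x\le y$ with $x\in R$ and $y\in R'$. By
the max-flow min-cut theorem, there are $R,R'\subseteq B$ with
\[
|B\setminus R|+|B\setminus R'|+\frac D{|B|}\,e(R,R')<(1-\zeta)|B| .
\]
So $B_1=R\cap R'$ satisfies $|B_1|>\zeta|B|+D\,e(B_1,B_1)/|B|$. Let
$\Delta=2|B|/D$, and let $B_2$ be the set of $x\in B_1$ with
$e(\{x\},B_1)\le\Delta$. Markov's inequality gives $|B_2|\ge\zeta|B|/2$. For
some power of two $b$, the set
$B_3=\{x\in B_2:\ b\le e(B_2,\{x\})<2b\}$ has
$|B_3|\ge\zeta|B|/(2\ell)=16\beta|B|$.

Select each element of $B_2$ independently with probability $1-e^{-1/b}$, and
let $W$ be the up-set of $B$ generated by the selected elements. For $x\in B_3$
we have $\Pr[x\notin W]\in[e^{-2},e^{-1}]$. So for any fixed set $E$, each
$x\in B_3$ lies in $W\triangle E$ with probability more than $1/8$. Each
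selection affects at most $\Delta$ of these events. By
Proposition~\ref{prop:readk},
\[
\Pr\big[\,|W\triangle E|\le\beta|B|\,\big]\le e^{-|B_3|/(128\Delta)} .
\]
This event always holds for some member $E$ of the net. Hence
$h\ge|B_3|/(128\Delta)\ge\zeta D/(512\ell)$.
\end{proof}

Start with $r=1$ on $P'$. In each round, apply Lemma~\ref{lem:core} to $r$. For
each window $B_t$, find a $D_t$-kernel $k$, where $D_t\ge1$ is the least power
of two for which one exists. Lemma~\ref{lem:kernel} gives
$D_t=O(H\ell/\zeta)$. Draw a batch whose size is a large constant times
\[
\ell\Big(1+|S_0|+\max_t\frac{D_t}{\zeta^2t|B_t|}\Big)\le H\poly(\ell/\eta).
\]
This size is computed without knowing $H$, and the bound holds for every $p$.
Define $u=r$ outside $S$, and $u=2\tilde p+1/|S_0|$ on $S_0$. For $x\in B_t$,
define
\[
u(x)=\sum_yk(x,y)\tilde p(y)+4t\Big(1-\sum_yk(x,y)\Big)+\zeta t .
\]
The new envelope is the monotone function
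$r'(x)=\min_{y\in P',\,y\ge x}\min(u(y),r(y))$.

Suppose $p$ is monotone and $p\le r$ on $P'$. By \eqref{eq:bern}, except with
probability $1/(1000N)$, we have $|\tilde p(x)-p(x)|\le\frac12(p(x)+1/|S_0|)$
for all $x\in S_0$, and $|\sum_yk(x,y)(\tilde p(y)-p(y))|\le\zeta t$ for every
window $B_t$ and every $x\in B_t$. On this event $u\ge p$, because $p$ is
monotone and at most $4t$ on $B_t$. Hence $p\le r'\le r$. Also $u(S_0)\le5$, and
the bounds on the column sums and the total sum of $k$ give
\begin{equation}\label{eq:slack}
u(B_t)\le p(B_t)+6\zeta t|B_t| .
\end{equation}
Apply Lemma~\ref{lem:core}(iv) to the maximizer for $\Psi(r')$. This gives
\[
\Psi(r')\le u(S)+g(P'\setminus S)\le7+\tfrac12\Psi(r).
\]

So after $\lceil\log N\rceil$ successful rounds, $p\le r$ and $\Psi(r)\le15$.
Output the objects $g,S_0,S_1$ for this $r$. Run one more round, and output
$\hat p=\min(u,r)$ on $S_1$. All rounds succeed with probability at least
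$0.99$. On $B_t$ we then have $0\le\hat p-p\le4t$, so \eqref{eq:slack} gives
\[
\sum_{B_t}(\hat p-p)^2\le24\zeta t^2|B_t|=\eta^2t^2|B_t| .
\]
Thus $\chi\le\eta^2g(S_1)$. The other bounds in \eqref{eq:goal} follow from
parts (ii)--(iv) of Lemma~\ref{lem:core}, with $f=p$.\qed

\section{Details of the Lower Bounds}\label{app:lb}

\subsection{Proof of Lemma~\ref{lem:smooth}}
(i) Let $\kappa=n/(2k)$. For a random $X\in\mathcal F$, let
$G=X+\sqrt\kappa\,\xi$, where $\xi$ is an independent standard Gaussian vector.
Each coordinate of $X$ has variance at most $1/4$, so the mutual information
satisfies
\[
I(X;G)\le\frac n2\ln\Big(1+\frac1{4\kappa}\Big)\le\frac k4 .
\]
Choose the law $\mu$ of $X$ to maximize $\mathrm{Ent}(X)-2I(X;G)$, where
$\mathrm{Ent}$ is Shannon entropy in nats. Comparison with the uniform law shows
that $\mathrm{Ent}(X)\ge k/2$. Since
$\mathrm{Ent}(X)\le\ln2+(1-\max\mu)k$, we get $1-\max\mu\ge1/4$. So two
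independent copies differ with probability at least $1/4$.

Let $f$ satisfy $\E f(X)=0$, and perturb $\mu$ to $(1+sf)\mu$ for small $|s|$.
This multiplies the density of $G$ by $1+s\,\E[f(X)\mid G]$. The mutual
information is the differential entropy of $G$ minus a constant. So at $s=0$,
the second derivatives of $\mathrm{Ent}(X)$ and $I(X;G)$ are $-\Var f(X)$ and
$-\Var\E[f(X)\mid G]$. Maximality gives
\[
\Var\E[f(X)\mid G]\le\tfrac12\Var f(X).
\]
An operator and its adjoint have the same norm. Hence every square-integrable
$R$ satisfies $\Var\E[R(G)\mid X]\le\frac12\Var R(G)$. By the law of total
variance, this says that
\begin{equation}\label{eq:maxcorr}
\Var\E[R(G)\mid X]\le\E\Var(R(G)\mid X).
\end{equation}

Gaussian convolution is a bijection on exponential polynomials. Indeed, on the
functions $x^\alpha e^{\langle a,x\rangle}$ with $a$ fixed, ordered by degree,
it is triangular with nonzero diagonal. So given $F$, we can choose an
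exponential polynomial $R$ with $\E R(x+\sqrt\kappa\,\xi)=F(x)$ for all $x$. The
Hermite expansion gives
\[
\Var R(x+\sqrt\kappa\,\xi)
=\sum_{l\ge1}\frac{\kappa^l}{l!}\big\|\E\nabla^lR(x+\sqrt\kappa\,\xi)\big\|^2
=\sum_{l\ge1}\frac{\kappa^l}{l!}\|\nabla^lF(x)\|^2 .
\]
Substituting this into \eqref{eq:maxcorr} proves (i).

(ii) The first two claims follow from the chain rule. For the product $X'$ of
$j$ copies, apply the Efron--Stein inequality, and then the second claim to each
copy with the others fixed. This gives
$\Var F(X')\le j\sum_{l\ge1}\frac{\kappa^l}{l!}\E\|\nabla^lF(X')\|^2$, and
$j\kappa^l\le(j\kappa)^l$.\qed

\subsection{Proof of Lemma~\ref{lem:mm}}
Let $\kappa=n/K$. It suffices to bound the change in the expectation of a
finitely supported test $\varphi:\mathbb N^n\to[0,1]$. Let $G(\lambda)$ be its
expectation under independent Poisson counts with mean vector $m\lambda/n$. This
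is an exponential polynomial.

\paragraph{Derivatives of a test.}
Let $\varrho_\mu$ be the product Poisson mass function with mean vector $\mu$.
The Charlier polynomials $\partial_\mu^\alpha\varrho_\mu/\varrho_\mu$ are
orthogonal under $\varrho_\mu$, with squared norms $\alpha!/\mu^\alpha$. By
Bessel's inequality,
$\sum_\alpha\frac{\mu^\alpha}{\alpha!}(\partial_\mu^\alpha\E\varphi)^2\le1$.
Substituting $\mu=m\lambda/n$ gives
\begin{equation}\label{eq:deriv}
\|\nabla^lG(\lambda)\|^2\le l!\,(2m/n)^l
\qquad\text{whenever all coordinates of $\lambda$ are at least }1/2 .
\end{equation}

\paragraph{An approximate integration by parts.}
Let $X$ have the law of the $X_i$. The map $R\mapsto(\E\nabla^jR(X))_{0\le j<L}$
is a linear bijection from polynomials of degree less than $L$ to tuples of
symmetric tensors, because it is triangular with respect to degree. So there are
tensors $c_j$, depending only on $L$ and the law of $X$, such that every such
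polynomial satisfies
\begin{equation}\label{eq:ibp}
\E\langle X,\nabla R(X)\rangle=\sum_{j=1}^{L-1}\langle c_j,\E\nabla^jR(X)\rangle .
\end{equation}
There is no term with $j=0$, since the left side vanishes on constants.

Let $w\in[-\frac1{2L},\frac1{2L}]^L$ be arbitrary, and let
$\lambda=\one+\sum_iw_iX_i$. Fix $i$, condition on the other copies, and put
$F(x)=G(\one+\sum_{i'\ne i}w_{i'}X_{i'}+w_ix)$. Let $R$ be the polynomial of
degree less than $L$ for which $\tilde F=F-R$ has $\E\nabla^j\tilde F(X)=0$ for
all $j<L$. Define
\[
b_j=(2\kappa)^j\,\E\|\nabla^j\tilde F(X)\|^2,\qquad u=4mw_i^2/K\le1/4 .
\]
For $j\ge L$, \eqref{eq:deriv} gives $b_j\le j!\,u^j$. For $1\le j<L$, apply
smoothness to each entry of $\nabla^j\tilde F$. Using
$(j+l)!\le2^{j+l}j!\,l!$, we get
\[
b_j\le\sum_{l\ge1}\frac{2^{-l}}{l!}\,b_{j+l}
\le(\sqrt e-1)\max_{1\le j'<L}b_{j'}+2^jj!\sum_{l\ge L-j}u^{j+l}.
\]
The last term is at most $(2Lu)^L$, and $\sqrt e-1<2/3$. Taking the maximum over
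$j$ shows that $b_1\le3(2Lu)^L$. Since $2Lu\le(2Lw_i)^2m/K$ and $|2Lw_i|\le1$,
Cauchy--Schwarz gives
\[
|\E\langle X,\nabla\tilde F(X)\rangle|\le\sqrt{\frac{n\,b_1}{2\kappa}}
\le2L|w_i|\,\Delta,\qquad\text{where }
\Delta=\sqrt{\tfrac32\,m^L/K^{L-1}} .
\]
Combine this with \eqref{eq:ibp}, average over the other copies, and divide by
$w_i$. We obtain
\begin{equation}\label{eq:partial}
\Big|\frac{\partial}{\partial w_i}\E G(\lambda)
-\sum_{j=1}^{L-1}w_i^{j-1}\langle c_j,\E\nabla^jG(\lambda)\rangle\Big|
\le2L\Delta .
\end{equation}
By continuity this also holds when $w_i=0$. The inner products in
\eqref{eq:partial} do not depend on $i$.

\paragraph{Moving the weights.}
Now let $w_i=\sigma w_i(\phi)$. For $1\le j<L$, the power sum $\sum_iw_i^j$ is a
trigonometric polynomial in $\phi$ of degree less than $L$ with period $2\pi/L$,
so it is constant. Thus $\sum_iw_i^{j-1}\,dw_i/d\phi=0$. Multiply the expression
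inside the absolute value in \eqref{eq:partial} by $dw_i/d\phi$ and sum over
$i$. The terms involving the $c_j$ cancel. Since $|dw_i/d\phi|\le1/(4L)$, we get
\[
\Big|\frac d{d\phi}\E G(\lambda_\phi)\Big|\le\frac{L\Delta}2 .
\]
Integrating over $[0,\pi/L]$ bounds the change by
$\pi\Delta/2\le2\sqrt{m^L/K^{L-1}}$.\qed

\section{Details on Grids, Width and Height}\label{app:app}

We prove Corollary~\ref{cor:app}.

\paragraph{Grids.}
Let $\zeta=\delta^2/(16\log n)$. Working from the top, partition $[n]$ into
$b=O(\log n/\zeta)$ intervals, each of which is a singleton or has length at
most $\zeta$ times the number of points above it. Let $E_i$ be the operator that
averages a function on $[n]^d$ over these intervals in coordinate $i$. The $E_i$
are commuting orthogonal projections. An up-set $U$ meets each line in direction
$i$ in a top segment, which splits at most one interval. Therefore
$\|(I-E_i)\one_U\|_2^2\le\zeta|U|$.

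Let $\mathcal V$ be the span of the eigenvectors of $\sum_i(I-E_i)$ with
eigenvalue at most $d/\log n$. Then
\[
\dim\mathcal V\le2^d\,b^d\,n^{d/\log n}=(4b)^d,\qquad
\operatorname{dist}(\one_U,\mathcal V)^2\le\frac{\zeta d|U|}{d/\log n}
=\frac{\delta^2|U|}{16}.
\]
Let $M$ be $\delta$-heavy and $Y=V(M)\up$. Intersect the up-sets in the
definition of $H_\delta(M)$ with $Y$. Their indicators have norm at most
$\sqrt{|Y|}$, and pairwise distances more than
$\sqrt{\delta|M|}\ge\delta\sqrt{|Y|}$. Their projections onto $\mathcal V$ are
therefore $\frac\delta2\sqrt{|Y|}$-separated. Comparing volumes gives
\[
H_\delta([n]^d)\le(4b)^d\ln(1+4/\delta)
\le\big(O(\log^2n/\delta^2)\big)^d\ln(1+4/\delta).
\]
Take the value $\delta=\ve^{O(1)}$ of Theorem~\ref{thm:main}(a). If $n$ is at
least a large enough power of $1/\ve$, then the base of the exponential is at
most $\sqrt n$. Since $\nu_\delta\le n^d$, part (a) follows.

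\paragraph{Width.}
An up-set is determined by its antichain of minimal elements. So
$H_\delta\le w\ln(N+1)$ for every $\delta$, and Theorem~\ref{thm:eff} gives the
upper bound. For $w$ disjoint chains of the same even length, take a perfect
matching. It is $\frac12$-heavy. The greedy packing of
Proposition~\ref{prop:anti}, applied to unions of whole chains, gives at least
$e^{w/8}$ up-sets that pairwise differ on more than $N/4$ elements. This proves
part (b).

\paragraph{Height.}
If chains have at most $a$ elements, then $V(M)$ is a union of at most $a$
antichains. One of them has size at least $2|M|/a\ge4\delta|M|$.
Proposition~\ref{prop:anti} gives $H_\delta(M)\ge|M|/(4a)$. Since $V(M)$ has
$4^{|M|}$ subsets, we also have $H_\delta(M)\le2|M|$. This proves part (c).\qed

\end{document}
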